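\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\eps}{\varepsilon}

\title{Almost Equivariant Maps Between Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

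\begin{document}

\begin{abstract}
Let a finitely generated group act, with Zariski dense images, on two compact quotients of noncompact simple Lie groups. We prove that a measurable map that almost intertwines the two actions is close to a constant or to an algebraic covering. It follows that two such actions are weakly equivalent only if they are isomorphic, and that each is a factor of every action weakly equivalent to it. In particular, the rigidity of weak equivalence that is known for strongly ergodic distal actions also holds for a class of mixing actions of free groups. For a finitely generated Zariski dense subgroup of $\SL_n(\Z)$, $n\geq 2$, we show that an almost equivariant self-map of the torus is close to a map $x\mapsto Nx+x_0$. The proofs rescale a divergent sequence of maps and classify the random fields that arise in the limit.
\end{abstract}

\maketitle

\section{Introduction}

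Let $\Gamma$ be a finitely generated group acting on probability spaces $X$ and $Y$, and suppose that measurable maps $\psi_k:X\to Y$ intertwine the two actions with an error that tends to zero. We ask whether the $\psi_k$ must approach maps that intertwine the actions exactly. For an infinite amenable group they need not: by the Rokhlin lemma, any two free actions are related by such a sequence. This article answers the question for actions on compact homogeneous spaces and on tori. The case to keep in mind is that of a free group.

The question belongs to the theory of weak containment, introduced by Kechris \cite{Kechris} and surveyed in \cite{BK}. Given measure preserving actions on standard atomless probability spaces, $Y$ is \textbf{weakly contained} in $(X,m)$ if there are measure preserving maps $\psi_k:X\to Y$ with
\begin{equation}\label{weak}
m\big(\gamma^{-1}\psi_k^{-1}(B)\,\triangle\,\psi_k^{-1}(\gamma^{-1}B)\big)\to 0
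\end{equation}
for every $\gamma\in\Gamma$ and every measurable $B\subset Y$; see \cite[Lem.~2.2]{ITD}. Two actions are \textbf{weakly equivalent} if each is weakly contained in the other. This relation is very coarse. Every free action weakly contains the Bernoulli shifts \cite{AW}, and its weak equivalence class contains uncountably many isomorphism classes \cite{TD}.

There are also results in the opposite direction. Ab\'ert and Elek proved that weakly equivalent strongly ergodic profinite actions are isomorphic \cite{AE}. Ioana and Tucker-Drob showed that the weak equivalence class of a strongly ergodic action remembers its maximal distal factor up to weak isomorphism, and they suggested that their results were likely to be optimal \cite[\S1]{ITD}. Ibarluc\'ia and Tsankov then proved that weakly equivalent strongly ergodic distal actions are isomorphic \cite{IT}. These arguments rest on invariant metrics along the fibers of a distal tower. They leave open whether any such rigidity holds for mixing actions, whose distal factors are trivial.

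To state our results, fix a finite symmetric generating set $S\ni 1$ of $\Gamma$. If $(Y,d)$ is a compact metric $\Gamma$-space and $\phi,\psi:X\to Y$ are measurable, set
\[
\dist(\phi,\psi)=\Big(\int_X d(\phi(x),\psi(x))^2\,dm(x)\Big)^{1/2},
\qquad
\df(\psi)=\max_{\gamma\in S}\ \dist(\psi\circ\gamma,\ \gamma\circ\psi).
\]
We call $\df(\psi)$ the \textbf{defect} of $\psi$.

A \textbf{homogeneous $\Gamma$-space} will mean a quotient $G/\Lambda$, where $G$ is a connected noncompact simple Lie group with trivial center and $\Lambda$ is a cocompact lattice, on which $\Gamma$ acts through a homomorphism $\rho:\Gamma\to G$ whose image is dense in the real Zariski topology. It carries its invariant probability measure and a Riemannian metric. An \textbf{algebraic covering} between two such spaces $G/\Lambda$ and $G'/\Lambda'$ is a map $g\Lambda\mapsto\Theta(g)h\Lambda'$, where $\Theta:G\to G'$ is an isomorphism with $\Theta\circ\rho=\rho'$ and $\Theta(\Lambda)\subset h\Lambda'h^{-1}$.

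\begin{thmA}
Let $X$ and $Y$ be homogeneous $\Gamma$-spaces. There are constants $\eps_0,C>0$ such that every measurable map $\psi:X\to Y$ with $\df(\psi)\leq\eps_0$ lies within distance $C\df(\psi)$ of an equivariant map. The latter is a constant or an algebraic covering.
\end{thmA}

A \textbf{toral $\Gamma$-space} is a torus $\T^n=\R^n/\Z^n$, $n\geq2$, on which $\Gamma$ acts through a homomorphism to $\SL_n(\Z)$ whose image is Zariski dense in $\SL_n(\R)$. Here the equivariant maps $x\mapsto Nx$ oscillate at arbitrarily small scales. Our second theorem says that they account for all almost equivariant maps.

\begin{thmB}
Let $\T^n$ be a toral $\Gamma$-space. There is a constant $C$ such that every measurable map $\psi:\T^n\to\T^n$ lies within distance $C\df(\psi)$ of a map $x\mapsto Nx+x_0$, where $N\in\Z$ and $x_0$ is fixed by $\Gamma$.
\end{thmB}

The two theorems carry the rigidity of weak equivalence beyond distal actions.

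\begin{corC}\leavevmode
\begin{enumerate}
\item Let $X$ and $Y$ be homogeneous $\Gamma$-spaces. Then $Y$ is weakly contained in $X$ if and only if there is an algebraic covering $X\to Y$. If $X$ and $Y$ are weakly equivalent, this covering is an isomorphism.
\item A homogeneous or toral $\Gamma$-space is a factor of every action that is weakly equivalent to it.
\end{enumerate}
\end{corC}

\begin{remark}
Embed the free group of rank two in $\PSL_2(\R)$ as a Schottky group. It then acts on $\PSL_2(\R)/\pi_1(\Sigma)$ for every closed Riemann surface $\Sigma$ of genus at least~$2$. These actions are free, and they are mixing by the Howe--Moore theorem. By Corollary~C, the weak equivalence class of the action determines $\Sigma$.
\end{remark}

\begin{remark}
The constants in Theorems~A and~B come from a compactness argument and are not explicit. We do not treat non-uniform lattices. In contrast with the distal case \cite{ITD}, we make no assertion about an arbitrary strongly ergodic action that weakly contains $X$.
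\end{remark}

The rigidity of \emph{exactly} equivariant measurable maps between homogeneous spaces goes back to Ratner \cite{Ratner} and Witte \cite{Witte}. For Zariski dense groups it follows from the measure classification of Benoist and Quint \cite{BQ2}, which we use to identify the equivariant maps in Theorem~A. Measure classification does not by itself control a sequence with defect tending to zero, because the graphs could equidistribute in $X\times Y$. On the torus, the maps $x\mapsto Nx$ do just that. Related forms of rigidity are the relative property~(T) of homogeneous actions, proved by Ioana and Shalom \cite{IS}, and the results of Aaserud and Popa on a stronger, uniform notion of approximate conjugacy \cite{AP}.

The proofs of Theorems~A and~B run in parallel. After the preliminary estimates of Section~\ref{Sec: walks}, they take three steps.

\medskip\noindent
{\bf Step 1. Regularity and rescaling.}
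In Section~\ref{Sec: rescaling} we show that if $\psi$ has small mean oscillation at one scale, then it is H\"older continuous in the mean at all smaller scales, up to an error bounded by its defect. The spectral gap on $X$ controls the large jumps of $\psi$, and the expansion of the action on $Y$ controls the small ones. We then rescale at the first scale where the oscillation reaches a fixed threshold, as in Zalcman's lemma \cite{Zalcman} and the bubbling analysis of Sacks and Uhlenbeck \cite{SU}. A divergent sequence with defect tending to zero produces a nonconstant random map from a vector space to $Y$, whose law is invariant under translations and under $\Gamma$.

\medskip\noindent
{\bf Step 2. Classification of invariant fields.}
In Section~\ref{Sec: fields} we compare Lyapunov exponents and find that such a random map sends the most contracted directions of suitable elements of $\Gamma$ into the most contracted leaves in $Y$. Translations commute, while opposite root subgroups of a simple group do not. This forces the map to be constant when $Y$ is homogeneous (Theorem~\ref{Liouville}). On the torus, the map must be a homothety (Theorem~\ref{homothety}).

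\medskip\noindent
{\bf Step 3. Return to the original maps.}
In the homogeneous case, Steps~1 and~2 exclude divergence. In the toral case, we remove the oscillation found in Step~2 by subtracting a multiple of the identity, which leaves the defect unchanged. See Section~\ref{Sec: proofs}, where we also deduce Corollary~C.

\bigskip
\section{Homogeneous spaces and tori: random walk estimates}
\label{Sec: walks}

In this section we fix notation, state the known results that we need, and derive two consequences of them. From now on, $X$ and $Y$ are either two homogeneous $\Gamma$-spaces or two copies of the same toral $\Gamma$-space. The letter $C$ denotes a constant that may change from line to line and never depends on the map $\psi$.

\subsection{Local coordinates}
Write $V_X$ for the Lie algebra $\g$ if $X=G/\Lambda$, and for $\R^n$ if $X=\T^n$. The group $\Gamma$ acts linearly and irreducibly on $V_X$. For $v\in V_X$ and $x\in X$, let $e^vx$ denote $\exp(v)x$ or $x+v$, respectively. The map $x\mapsto e^vx$ preserves the invariant probability measure $m$, and
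\[
\gamma(e^vx)=e^{\gamma v}(\gamma x)\qquad(\gamma\in\Gamma).
\]
A Euclidean norm on $V_X$ gives a right-invariant Riemannian metric on $G$ or $\R^n$, and hence a metric $d$ on $X$. We scale it so that $X$ has diameter at most $1$. As $X$ is compact, there is $\iota_X>0$ such that for every $x$ the map $v\mapsto e^vx$ is injective on $\{|v|\leq2\iota_X\}$, satisfies
\begin{equation}\label{chart}
\tfrac12|v|\leq d(x,e^vx)\leq|v|
\end{equation}
there, and sends this ball onto a set containing the closed $\iota_X$-ball about $x$. The same notation applies to $Y$.

\subsection{Spectral gap and Lyapunov exponents}
Let $\mu$ be the uniform probability measure on $S$, let $\mu^j$ be its $j$-th convolution power, and put $Mf=\int f\circ\gamma\,d\mu(\gamma)$.

An element of $G$ or of $\SL_n(\R)$ is \textbf{loxodromic} if its Jordan projection lies in the open Weyl chamber. Such an element $g$ acts semisimply on $V_X$. Write $\chi_1^X(g)>\chi_2^X(g)$ for the logarithms of the two largest distinct moduli of its eigenvalues. The \textbf{top space} of $g$ is the subspace of $V_X$ that belongs to the eigenvalues of largest modulus. In the toral case it is a line. In the homogeneous case it is a conjugate of the root space $\g_\beta$, where $\beta$ is the highest restricted root.

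We use the following three facts, for both $X$ and $Y$.
\begin{itemize}
\item[(R1)] There is $\theta<1$ such that $\|Mf-\int f\|_2\leq\theta\,\|f-\int f\|_2$ for all $f\in L^2(X)$.
\item[(R2)] There is $\lambda_X>0$ such that, if $\gamma$ has law $\mu^j$, then $j^{-1}\log\|\gamma\|_{V_X}\to\lambda_X$ in probability. Moreover $j^{-1}\int\log(|\gamma v|/|v|)\,d\mu^j(\gamma)\to\lambda_X$ uniformly for $v\in V_X\smallsetminus\{0\}$.
\item[(R3)] If $\gamma$ has law $\mu^j$, then its image is loxodromic with probability tending to $1$. In probability, $\chi_1^X(\gamma)/j\to\lambda_X$ and $\chi_2^X(\gamma)/j\to\lambda_X'$, where $\lambda_X'<\lambda_X$.
\end{itemize}
For tori, (R1) is contained in \cite{BG}: the spectral gap fails only if $\Gamma$ acts on a nontrivial factor torus through a virtually abelian group. For $G/\Lambda$, the mean zero functions have no almost $G$-invariant vectors \cite[Ch.~III, \S1]{Margulis}, and (R1) follows from \cite[Thm.~C]{Shalom} because the closure of $\rho(\Gamma)$ is not amenable; see also \cite{FS}. Fact (R2) is Furstenberg's theorem \cite[Ch.~4]{BQbook}. Fact (R3) holds because the Jordan projection of $\gamma$, divided by $j$, converges to the Lyapunov vector, which lies in the open Weyl chamber \cite[Ch.~10 and~14]{BQbook}.

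\subsection{Separation of nearby points}
The next estimate uses a drift function of the kind introduced by Eskin and Margulis \cite{EM} and applied near the diagonal by Benoist and Quint \cite{BQ1}. It is important for us that the rate $a$ can be taken arbitrarily close to $\lambda_Y$.

\begin{lem}\label{separation}
Let $0<a<\lambda_Y$. There are $j_0\geq1$ and $0<c<1$ such that
\[
\int d(\gamma y,\gamma y')\,d\mu^j(\gamma)\ \geq\ c\,\min\big(1,\ e^{aj}d(y,y')\big)
\]
for all $y,y'\in Y$ and all positive multiples $j$ of $j_0$.
\end{lem}

\begin{proof}
By (R2), choose $j_0$ so that $\int\log\frac{|\gamma v|}{2|v|}\,d\mu^{j_0}\geq aj_0+1$ for all nonzero $v\in V_Y$. The integrand is uniformly bounded. Since $e^{-t}\leq1-t+t^2$ for $|t|\leq1$, there is $p>0$ with
\[
\int\Big(\frac{|\gamma v|}{2|v|}\Big)^{-p}d\mu^{j_0}(\gamma)\leq 1-paj_0\leq e^{-paj_0}\qquad(v\neq0).
\]
Let $y\neq y'$. If $d(y,y')$ is small enough, write $y'=e^vy$ with $v$ small. By \eqref{chart}, we have $d(\gamma y,\gamma y')/d(y,y')\geq|\gamma v|/(2|v|)$ on the support of $\mu^{j_0}$. For all other pairs, $d(\gamma y,\gamma y')$ is bounded below on this support. Hence there is a constant $B$ such that
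\[
\int d(\gamma y,\gamma y')^{-p}\,d\mu^j(\gamma)\leq e^{-paj}\,d(y,y')^{-p}+B
\]
for $j=j_0$. Iterating and summing a geometric series, we get the same inequality for all multiples $j$ of $j_0$, with a larger $B$. The right side is at most $(1+B)\min(1,e^{aj}d(y,y'))^{-p}$. Jensen's inequality gives the lemma with $c=(1+B)^{-1/p}$.
\end{proof}

\subsection{Equivariant maps}
We recall the theorem of Benoist and Quint \cite[Thm.~1.1]{BQ2}. Let $\Delta$ be a lattice in a real Lie group $H$. Consider a finitely generated subgroup of $H$ whose adjoint image has Zariski closure that is Zariski connected and semisimple with no compact factor. Then every ergodic invariant probability measure on $H/\Delta$ is supported on a single closed orbit of its stabilizer.

\begin{lem}\label{exact}
An equivariant measurable map $\psi:G/\Lambda\to G'/\Lambda'$ between homogeneous $\Gamma$-spaces agrees almost everywhere with a constant or with an algebraic covering.
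\end{lem}

\begin{proof}
By Goursat's lemma, the Zariski closure of $(\rho,\rho')(\Gamma)$ is the product of the two simple groups or the graph of an isomorphism. So the theorem above applies to the ergodic measure $\nu=(\mathrm{id},\psi)_*m$. Let $Q\subset G\times G'$ be its stabilizer. Then $\nu$ is a smooth measure on a closed $Q$-orbit, whose dimension is $\dim Q$.

The projection of this orbit to $G/\Lambda$ has constant rank. It is a submersion because it sends $\nu$ to $m$, and its fibers are discrete because $\nu$ is carried by a graph. Thus the Lie algebra of $Q$ is the graph of a homomorphism $T:\g\to\g'$. As $Q$ contains $(\rho,\rho')(\Gamma)$, the map $T$ commutes with $\Gamma$.

If $T=0$, then $\nu$ is invariant under $G\times\{1\}$ and $\psi$ is constant. Otherwise $T$ is an isomorphism, by irreducibility. It integrates to an isomorphism $\Theta:G\to G'$ with $\Theta\circ\rho=\rho'$, and $Q$ contains the graph of $\Theta$. So $\psi(gx)=\Theta(g)\psi(x)$ for every $g$ and almost every $x$. By Fubini's theorem, $\psi$ agrees almost everywhere with an algebraic covering.
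\end{proof}

\bigskip
\section{Regularity and rescaling}
\label{Sec: rescaling}

This section contains Step~1. We attach a scale to each Borel map $\psi:X\to Y$, and we describe sequences with small defect according to whether their scales tend to zero.

\subsection{Mean oscillation}
Define
\[
q_\psi(r)=\max_{|v|\leq r}\ \dist(\psi\circ e^v,\ \psi).
\]
The maximum exists because translations act continuously on $L^2(X)$. The function $q_\psi$ is nondecreasing and subadditive, and it tends to $0$ with $r$. In particular it is continuous. Put $R_0=\iota_X/2$. The following pointwise bound is of the type used by Haj{\l}asz to define Sobolev spaces \cite{Hajlasz}.

\begin{lem}\label{gradient}
There is $C_0\geq1$ with the following property. For each $\psi$ and each $0<R\leq R_0$ there is a function $D\geq0$ on $X$ such that $\|D\|_2\leq C_0\,q_\psi(R)$ and
\[
d(\psi(x),\psi(x'))\leq D(x)+D(x')\qquad\text{whenever } d(x,x')\leq R.
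\]
\end{lem}

\begin{proof}
Choose $C_1$ so that every ball of radius $R\leq R_0$ has measure at least $R^{\dim X}/C_1$, and set
\[
D(x)=C_1R^{-\dim X}\int_{B(x,2R)}d(\psi(x),\psi(z))\,dm(z).
\]
If $d(x,x')\leq R$, then $B(x,R)\subset B(x,2R)\cap B(x',2R)$. Averaging the triangle inequality over $z\in B(x,R)$ gives the pointwise bound. By \eqref{chart}, $D(x)$ is at most a constant times the average of $d(\psi(x),\psi(e^ux))$ over $|u|\leq4R$. Therefore $\|D\|_2\leq Cq_\psi(4R)\leq4Cq_\psi(R)$.
\end{proof}

\subsection{Decay of oscillation}
Apply Lemma~\ref{separation} with $a=\lambda_Y/2$, and write $c_0$ for the resulting constant $c$. Set $\delta=c_0/(4C_0)$.

\begin{prop}\label{decay}
There are constants $L\geq2$ and $C$ such that the following hold for every $\psi:X\to Y$.
\begin{enumerate}
\item If $0<R\leq R_0$ and $q_\psi(R)\leq\delta$, then $q_\psi(R/L)\leq\frac12q_\psi(R)+C\df(\psi)$.
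\item If $\phi:X\to Y$ is equivariant and $\dist(\psi,\phi)\leq c_0/2$, then $\dist(\psi,\phi)\leq C\df(\psi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a multiple $j$ of $j_0$ so large that
\begin{equation}\label{choice}
\frac{2C_0}{c_0}\big(e^{-aj}+2\theta^j\big)\leq\frac12,
\end{equation}
and let $L\geq2$ bound $\|\gamma\|_{V_X}$ on the support of $\mu^j$. Put
\[
\eta(x)=\int d(\psi(\gamma x),\gamma\psi(x))\,d\mu^j(\gamma).
\]
Since $\Gamma$ preserves $m$ and acts on $Y$ by Lipschitz maps, $\|\eta\|_2\leq C\df(\psi)$.

We will use an elementary implication. If $0\leq t\leq1$, $0\leq h\leq c_0/2$ and $E\geq0$, then
\begin{equation}\label{elementary}
c_0\min(1,e^{aj}t)\leq h+E\quad\Longrightarrow\quad t\leq\frac{e^{-aj}h+2E}{c_0}.
\end{equation}
Indeed, if $E<c_0/2$, then the minimum is less than $1$ and so equals $e^{aj}t$. If $E\geq c_0/2$, then $t\leq1\leq2E/c_0$.

To prove (1), let $D$ be given by Lemma~\ref{gradient}, and let $|v|\leq R/L$. Write $x'=e^vx$ and $t(x)=d(\psi(x),\psi(x'))$. For $\gamma$ in the support of $\mu^j$ we have $d(\gamma x,\gamma x')\leq R$, so that
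\[
d(\psi(\gamma x),\psi(\gamma x'))\leq D(\gamma x)+D(\gamma x').
\]
Average over $\gamma$, and apply Lemma~\ref{separation} to the points $\psi(x)$ and $\psi(x')$. We obtain
\[
c_0\min(1,e^{aj}t(x))\leq M^jD(x)+M^jD(x')+\eta(x)+\eta(x')\leq h+E(x),
\]
where $h=2\int D$, $E(x)=E_0(x)+E_0(x')$, and $E_0=|M^jD-\int D|+\eta$. Now $h\leq2C_0q_\psi(R)\leq c_0/2$, and (R1) gives $\|E\|_2\leq2\theta^jC_0q_\psi(R)+C\df(\psi)$. By \eqref{elementary} and \eqref{choice}, $\|t\|_2\leq\frac12q_\psi(R)+C\df(\psi)$.

To prove (2), let $t(x)=d(\psi(x),\phi(x))$. This time Lemma~\ref{separation} gives
\[
c_0\min(1,e^{aj}t)\leq M^jt+\eta.
\]
Apply \eqref{elementary} with $h=\int t$ and $E=|M^jt-\int t|+\eta$. By (R1) and \eqref{choice}, we find that $\|t\|_2\leq\frac12\|t\|_2+C\df(\psi)$.
\end{proof}

Define the \textbf{scale} of $\psi$ to be the positive number
\[
r(\psi)=\max\{r\leq R_0:\ q_\psi(r)\leq\delta\}.
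\]
Proposition~\ref{decay}(1) applies to every $R\leq r(\psi)$. Iterating it, we get
\begin{equation}\label{Holder}
q_\psi\big(t\,r(\psi)\big)\leq C\big(t^\alpha+\df(\psi)\big)\qquad(t\geq0),
\end{equation}
with $\alpha=\log2/\log L$. (For $t\geq1$ this is trivial, as $q_\psi\leq1$.)

\begin{lem}\label{compact}
If $\df(\psi_k)\to0$ and $\inf_k r(\psi_k)>0$, then a subsequence of $\psi_k$ converges to an equivariant map.
\end{lem}

\begin{proof}
Embed $Y$ smoothly in a Euclidean space. Convolution with a smooth probability density supported in $\{e^v:|v|\leq r\}$ is a compact operator on $L^2(X)$, and it moves $\psi_k$ by at most $Cq_{\psi_k}(r)$. By \eqref{Holder}, $\limsup_kq_{\psi_k}(r)\to0$ as $r\to0$. So the sequence is totally bounded in $L^2$. Any limit takes values in $Y$ and has defect zero.
\end{proof}

\subsection{Rescaled limits}
Write $V=V_X$, and give the space $Y^V$ of all maps $F:V\to Y$ its product $\sigma$-algebra. An \textbf{invariant field} is a probability measure $\PP$ on $Y^V$ with three properties.
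\begin{itemize}
\item[(F1)] It is invariant under the translations $F\mapsto F(u+\cdot)$, $u\in V$.
\item[(F2)] It is invariant and ergodic under the action $(\gamma F)(v)=\gamma F(\gamma^{-1}v)$ of $\Gamma$.
\item[(F3)] There is a constant $C$ with $\EE\,d(F(0),F(v))\leq C|v|^\alpha$ for all $v\in V$.
\end{itemize}
We say that it is \textbf{constant} if for each $v$ we have $F(v)=F(0)$ almost surely. Note that, by (F2),
\begin{equation}\label{law}
(\gamma F(0),\ \gamma F(v))\quad\text{has the same law as}\quad(F(0),\ F(\gamma v)).
\end{equation}

\begin{prop}\label{rescaling}
Suppose that $\df(\psi_k)\to0$ and $r_k=r(\psi_k)\to0$. For a random point $x$ of $(X,m)$, set
\[
F_k^x(v)=\psi_k(e^{r_kv}x).
\]
After passing to a subsequence, there is a nonconstant invariant field such that the tuple $(F_k(v_{1,k}),\dots,F_k(v_{l,k}))$ converges in law to $(F(v_1),\dots,F(v_l))$ whenever $v_{i,k}\to v_i$ for $i=1,\dots,l$.
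\end{prop}

\begin{proof}
If $u_k\to u$ and $v_k\to v$, then $e^{r_ku_k}=e^{r_kw_k}e^{r_kv_k}$ with $w_k\to u-v$. So \eqref{Holder} gives
\begin{equation}\label{equicontinuity}
\limsup_{k\to\infty}\ \dist\big(F_k(u_k),F_k(v_k)\big)\leq C|u-v|^\alpha.
\end{equation}
Choose a subsequence along which the joint laws converge for all tuples from a countable dense subset of $V$. By \eqref{equicontinuity}, they converge for all tuples, and also for convergent sequences of tuples. Kolmogorov's extension theorem provides $\PP$, and (F3) follows from \eqref{equicontinuity}.

Replacing $x$ by $e^{r_ku}x$ preserves $m$ and changes $F_k^x(v)$ into $F_k^x(w_k)$, where $w_k\to u+v$. This proves (F1).

Next, $F_k^{\gamma x}(v)=\psi_k(\gamma e^{r_k\gamma^{-1}v}x)$ lies within $O(\df(\psi_k))$ of $(\gamma F_k^x)(v)$ in the $L^2$ sense. Let $f$ be a continuous function of finitely many coordinates on $Y^V$, and write $f_k(x)=f(F_k^x)$. Then $\|f_k\circ\gamma-(f\circ\gamma)_k\|_2\to0$. It follows that $\PP$ is $\Gamma$-invariant, and that (R1) passes to the limit:
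\[
\|Mf-\EE f\|_{L^2(\PP)}\leq\theta\,\|f-\EE f\|_{L^2(\PP)}.
\]
Such functions $f$ are dense in $L^2(\PP)$, so $\PP$ is ergodic.

Finally, $q_{\psi_k}(r_k)=\delta$ once $r_k<R_0$. Choose $|v_k|\leq1$ with $\dist(F_k(v_k),F_k(0))=\delta$. If $v$ is a limit point of $v_k$, then $\EE\,d(F(0),F(v))^2=\delta^2$. So the field is not constant.
\end{proof}

\bigskip
\section{Classification of invariant fields}
\label{Sec: fields}

We now carry out Step~2. Throughout this section, $\PP$ is a fixed invariant field.

\subsection{Improving the H\"older exponent}
The exponent $\alpha$ in (F3) may be very small. Outside an event of small probability, it can be replaced by any number below the ratio of the Lyapunov exponents.

\begin{lem}\label{modulus}
Let $0<\kappa<\lambda_Y/\lambda_X$. There are $C,\alpha'>0$ such that, for all sufficiently small $v\neq0$,
\[
\PP\big(d(F(0),F(v))\geq|v|^\kappa\big)\leq C|v|^{\alpha'}.
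\]
\end{lem}

\begin{proof}
Choose $0<a<\lambda_Y$ and $b>\lambda_X$ with $\kappa b<a$, and let $j_0$ and $c$ be given by Lemma~\ref{separation} for this $a$. Let $j$ be the least multiple of $j_0$ with $e^{-aj}\leq|v|^\kappa$, so that $e^{bj}\leq C|v|^{-\kappa b/a}$. Put $\Gamma_j=\{\gamma:\|\gamma\|_V\leq e^{bj}\}$. If $v$ is small, then $j$ is large, and $\mu^j(\Gamma_j)\geq1-c/2$ by (R2).

As $d\leq1$, Lemma~\ref{separation} shows that on the event $d(F(0),F(v))\geq|v|^\kappa$ we have
\[
\int_{\Gamma_j}d(\gamma F(0),\gamma F(v))\,d\mu^j(\gamma)\geq c/2.
\]
By \eqref{law} and (F3), the expectation of the left side is at most $C(e^{bj}|v|)^\alpha$. Markov's inequality gives the result with $\alpha'=\alpha(1-\kappa b/a)$.
\end{proof}

\subsection{The most contracted directions}
Fix $\kappa>0$ with $\lambda_Y'<\kappa\lambda_X<\lambda_Y$. By (R3), there is $g_0\in\Gamma$ that is loxodromic for both $X$ and $Y$ and satisfies
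\begin{equation}\label{gap}
\kappa\,\chi_1^X(g_0)>\chi_2^Y(g_0).
\end{equation}
Let $W\subset V$ and $U\subset V_Y$ be its top spaces, and set $\gamma_0=g_0^{-1}$. Then $\gamma_0$ contracts both $W$ and $U$, and
\[
|\gamma_0^jw|\leq Ce^{-j\chi_1^X(g_0)}|w|\qquad(w\in W,\ j\geq0).
\]
If $u\in V_Y\smallsetminus U$, then $|\gamma_0^ju|$ is bounded below by a positive multiple of $e^{-j\chi_2^Y(g_0)}$.

\begin{prop}\label{leaves}
For each $w\in W$ there is a random vector $\xi(w)\in U$, unique up to null sets, such that $F(w)=e^{\xi(w)}F(0)$ almost surely. Moreover, $\xi(w)\to0$ in probability as $w\to0$.
\end{prop}

\begin{proof}
For each $y\in Y$, the map $u\mapsto e^uy$ is injective on $U$. Indeed, a large power of $\gamma_0$ carries any two elements of $U$ into the ball $\{|u|\leq2\iota_Y\}$. This gives uniqueness, and it shows that $u$ is a Borel function of the pair $(y,e^uy)$.

Let $w\neq0$ be small, and write $y=F(0)$ and $y'=F(w)$. By \eqref{law} and Lemma~\ref{modulus}, outside an event of probability at most $C\sum_j|\gamma_0^jw|^{\alpha'}\leq C|w|^{\alpha'}$, we have
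\[
d(\gamma_0^jy,\gamma_0^jy')\leq|\gamma_0^jw|^\kappa\qquad\text{for all }j\geq0.
\]
In that case $\gamma_0^jy'=e^{u_j}\gamma_0^jy$ with $|u_j|\leq2|\gamma_0^jw|^\kappa$. Since $w$ is small, both $u_{j+1}$ and $\gamma_0u_j$ have norm at most $2\iota_Y$. They both carry $\gamma_0^{j+1}y$ to $\gamma_0^{j+1}y'$, so they are equal. Thus
\[
|\gamma_0^ju_0|\leq Ce^{-j\kappa\chi_1^X(g_0)}\qquad(j\geq0),
\]
and \eqref{gap} forces $u_0\in U$. We have shown that, with probability $1-O(|w|^{\alpha'})$, there is $u_0\in U$ with $F(w)=e^{u_0}F(0)$ and $|u_0|\leq2|w|^\kappa$.

Now let $w\in W$ be arbitrary. By \eqref{law}, the probability that $F(w)\in e^UF(0)$ does not change when $w$ is replaced by $\gamma_0^jw$. Letting $j\to\infty$, we see that it equals $1$.
\end{proof}

By (F2), the proposition also holds for the pair $(gW,gU)$, for any $g\in\Gamma$. By (F1), we may then write
\begin{equation}\label{increment}
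F(v+w)=e^{\xi_g(v,w)}F(v)\qquad(v\in V,\ w\in gW).
\end{equation}
Here $\xi_g(v,w)\in gU$ has a law that does not depend on $v$, and it tends to $0$ in probability as $w\to0$.

\subsection{Fields with values in a homogeneous space}
Suppose that $Y=G'/\Lambda'$, and let $\beta$ be the highest restricted root of $\g'$. Call two subspaces of $\g'$ \textbf{opposite} if they form a pair conjugate to $(\g'_\beta,\g'_{-\beta})$. The corresponding subgroups admit no small parallelograms, apart from degenerate ones.

\begin{lem}\label{parallelogram}
Let $U_1$ and $U_2$ be opposite. If $A_1,B_1\in U_1$ and $A_2,B_2\in U_2$ are sufficiently small and
\[
e^{A_2}e^{A_1}=e^{B_1}e^{B_2}
\]
in $G'$, then $A_1=0$ or $B_2=0$.
\end{lem}

\begin{proof}
We may assume that $U_1=\g'_\beta$ and $U_2=\g'_{-\beta}$. A nonzero element of $U_1$ is the raising operator of an $\mathfrak{sl}_2$-triple whose neutral element is the coroot of $\beta$. The space $U_2$ has weight $-2$ for this triple, so the raising operator is injective on it. Hence the bracket of nonzero elements of $U_1$ and $U_2$ is a nonzero element of $\g'_0$. By compactness, the distance from $[A_1,A_2]$ to $U_1\oplus U_2$ is at least a positive constant times $|A_1||A_2|$.

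Let $\eps$ be the largest norm of the four vectors, and put $\sigma=|A_1||A_2|+|B_1||B_2|$. Every nonlinear term of the Baker--Campbell--Hausdorff series involves both variables, so
\[
(A_1-B_1)+(A_2-B_2)=\tfrac12[A_1,A_2]+\tfrac12[B_1,B_2]+O(\eps\sigma).
\]
As $U_1\cap U_2=0$, we get $A_i-B_i=O(\sigma)$ for $i=1,2$. Therefore
\[
[B_1,B_2]=[A_1,A_2]+O(\eps\sigma)\qquad\text{and}\qquad\sigma=2|A_1||A_2|+O(\eps\sigma).
\]
It follows that $[A_1,A_2]$ lies within $O(\eps\sigma)$ of $U_1\oplus U_2$, and so $\sigma=O(\eps\sigma)$. For small $\eps$ this means that $\sigma=0$. Then $A_2=B_2$ and $|A_1||B_2|=0$.
\end{proof}

\begin{thm}\label{Liouville}
If $Y$ is a homogeneous $\Gamma$-space, then every invariant field is constant.
\end{thm}

\begin{proof}
The space $U$ is a conjugate of $\g'_\beta$, and it is stabilized by a minimal parabolic subgroup of $G'$. The longest element of the Weyl group sends $\beta$ to $-\beta$. So $U$ and $gU$ are opposite for all $g$ in the corresponding big Bruhat cell, which is a nonempty Zariski open set. By Zariski density, for any $K$ we can choose $g_1,\dots,g_K\in\Gamma$ one at a time so that the spaces $g_iU$ are pairwise opposite.

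Fix $w\in W$, and let $p=\PP(F(w)\neq F(0))$. For $j\geq0$, put $w_i=g_i\gamma_0^jw$, and let $\Omega_i$ be the event $F(w_i)\neq F(0)$. By \eqref{law}, each $\Omega_i$ has probability $p$, whatever the value of $j$. We claim that the pairwise intersections of these events have probability tending to $0$ as $j\to\infty$.

It suffices to consider $\Omega_1$ and $\Omega_2$. Apply \eqref{increment} to the four sides of the parallelogram spanned by $w_1$ and $w_2$:
\begin{align*}
F(w_1)&=e^{A_1}F(0), & F(w_1+w_2)&=e^{A_2}F(w_1),\\
F(w_2)&=e^{B_2}F(0), & F(w_1+w_2)&=e^{B_1}F(w_2).
\end{align*}
Here $A_i,B_i\in g_iU$, and all four vectors tend to $0$ in probability as $j\to\infty$. The elements $e^{A_2}e^{A_1}$ and $e^{B_1}e^{B_2}$ send $F(0)$ to the same point, so they are equal when the four vectors are small. By Lemma~\ref{parallelogram}, with probability tending to $1$ we have $F(w_1)=F(0)$ or $F(w_2)=F(0)$. This proves the claim.

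The claim gives $Kp\leq1$. As $K$ was arbitrary, $p=0$. By (F1) and (F2), the set of $v$ such that $F(v)=F(0)$ almost surely is a $\Gamma$-invariant subgroup of $V$. It contains $W$, so it contains $\sum_{g\in\Gamma}gW=V$.
\end{proof}

\subsection{Fields with values in a torus}

\begin{thm}\label{homothety}
If $X=Y=\T^n$, then for every invariant field there is a constant $s\in\R$ such that, for each $v\in\R^n$, we have $F(v)=F(0)+sv$ almost surely.
\end{thm}

\begin{proof}
Here $U=W$ is a line. Let $\mathcal L$ be the set of lines $gW$, $g\in\Gamma$. For $w\neq0$ on a line of $\mathcal L$, formula \eqref{increment} reads
\[
F(v+w)=F(v)+s(v,w)\,w
\]
for a unique real random variable $s(v,w)$. By uniqueness, the value of $s(gv,gw)$ at $gF$ is the value of $s(v,w)$ at $F$.

Let $W_0\neq W_1$ be lines of $\mathcal L$. By Zariski density, no finite union of hyperplanes contains all the lines of $\mathcal L$. So we can choose $W_2,\dots,W_n\in\mathcal L$ such that any $n$ of the lines $W_0,\dots,W_n$ span $\R^n$. Let $v,w\in W_0$ be nonzero, and write $w=w_1+\dots+w_n$ with $w_i\in W_i$. The $w_i$ form a basis of $\R^n$. For $u=0$ and for $u=v$, we have
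\[
s(u,w)\,w=\sum_{i=1}^ns(u+w_1+\dots+w_{i-1},\,w_i)\,w_i\pmod{\Z^n}.
\]
The parallelogram spanned by $v$ and $w_1$ gives
\[
s(0,v)\,v+s(v,w_1)\,w_1=s(0,w_1)\,w_1+s(w_1,v)\,v\pmod{\Z^n}.
\]
As $v,w\to0$, every term tends to $0$ in probability. So these identities hold in $\R^n$ with probability tending to $1$. Comparing coefficients of $w_1$, we find that
\begin{equation}\label{slopes}
s(v,w)=s(v,w_1)=s(0,w_1)=s(0,w)
\end{equation}
with probability tending to $1$ as $v,w\to0$.

A conjugate of $\gamma_0$ in $\Gamma$ contracts $W_0$, and applying it to $v$ and $w$ does not change the probability that $s(v,w)=s(0,w)$. This probability is therefore $1$ for all nonzero $v,w\in W_0$. It follows that $w\mapsto s(0,w)w$, extended by $0$ at the origin, is an additive map from $W_0$ to random vectors. It is continuous in probability, so it is linear. Thus $s(0,w)$ is almost surely equal to a random variable $s_{W_0}$ that does not depend on $w\in W_0$.

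The same holds for every line of $\mathcal L$, and the last equality in \eqref{slopes} now shows that $s_{W_0}=s_{W_1}$ almost surely. The common value of these random variables is $\Gamma$-invariant, so by ergodicity it is a constant $s$. By (F1), we have $F(v+w)=F(v)+sw$ almost surely, for every $v\in\R^n$ and every $w$ on a line of $\mathcal L$. These lines span $\R^n$.
\end{proof}

\bigskip
\section{Stability and weak containment}
\label{Sec: proofs}

In this section we combine the rescaling argument with the classification of invariant fields, and we prove the results stated in the introduction.

\subsection{Proof of Theorem~A}
Let $\psi_k:X\to Y$ be any sequence with $\df(\psi_k)\to0$. If $r(\psi_k)\to0$ along a subsequence, then Proposition~\ref{rescaling} gives a nonconstant invariant field, contrary to Theorem~\ref{Liouville}. So the scales are bounded below. By Lemma~\ref{compact}, a subsequence converges to an equivariant map.

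Consequently there is $\eps_0>0$ such that every map $\psi$ with $\df(\psi)\leq\eps_0$ lies within $c_0/2$ of an equivariant map $\phi$. By Proposition~\ref{decay}(2), $\dist(\psi,\phi)\leq C\df(\psi)$. By Lemma~\ref{exact}, $\phi$ is a constant or an algebraic covering. \qed

\subsection{Proof of Theorem~B}
First let $\phi:\T^n\to\T^n$ be equivariant. For a random point $x$, the law of $v\mapsto\phi(x+v)$ is an invariant field: (F1) is clear, (F2) follows from the ergodicity of $m$, and (F3) follows from \eqref{Holder}. By Theorem~\ref{homothety}, there is $s\in\R$ such that $\phi(x+v)=\phi(x)+sv$ for every $v$ and almost every $x$. Taking $v\in\Z^n$ shows that $s\in\Z$. Then $\phi(x)-sx$ is invariant under translations, so it is a constant, which is fixed by $\Gamma$. Thus the equivariant maps are those listed in the theorem.

Now suppose that $\df(\psi_k)\to0$. Write $\psi-N$ for the map $x\mapsto\psi(x)-Nx$; it has the same defect as $\psi$. After subtracting a suitable integer from each $\psi_k$, we may assume that
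\begin{equation}\label{maximal}
r_k:=r(\psi_k)>\tfrac12\sup_{N\in\Z}\ r(\psi_k-N).
\end{equation}
We claim that $\inf_kr_k>0$. If not, pass to a subsequence with $r_k\to0$ and apply Proposition~\ref{rescaling}. By Theorem~\ref{homothety}, the limit satisfies $F(v)=F(0)+sv$ for a constant $s$. Let $N_k=\lfloor s/r_k\rfloor$, so that $N_kr_k\to s$. For every convergent sequence $v_k$, the function
\[
x\mapsto\psi_k(x+r_kv_k)-\psi_k(x)-N_kr_kv_k
\]
tends to $0$ in measure. Therefore $q_{\psi_k-N_k}(3r_k)\to0$, and $r(\psi_k-N_k)\geq3r_k$ for large $k$. This contradicts \eqref{maximal}.

By Lemma~\ref{compact}, a subsequence of the modified maps $\psi_k$ converges to an equivariant map. Adding back the integers, we conclude that there is $\eps_0>0$ such that every map with defect at most $\eps_0$ lies within $c_0/2$ of an equivariant map. Proposition~\ref{decay}(2) gives the theorem for these maps. For all other maps it holds with $C=1/\eps_0$, since $\dist\leq1$. \qed

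\subsection{Proof of Corollary~C}
We begin with two observations. Condition \eqref{weak}, applied to partitions of $Y$ into small sets, implies that $\df(\psi_k)\to0$. Also, the distance from a measure preserving map with values in $Y$ to any constant map is bounded below by a positive number that depends only on $Y$.

If $Y$ is weakly contained in $X$, these observations and Theorem~A give an algebraic covering $X\to Y$. The converse is immediate. If there are coverings in both directions, then the two group isomorphisms are inverse to each other, by Zariski density. Comparing covolumes shows that both coverings have degree one. This proves (1).

To prove (2), take $Y=X$, and let $(Z,\nu)$ be weakly equivalent to $X$. Fix a small $\eps>0$. Choose a measure preserving map $\zeta:Z\to X$ with $\df(\zeta)<\eps$, and measure preserving maps $\pi_k:X\to Z$ that satisfy \eqref{weak}. The $\pi_k$ pull back an invariant subset of $Z$ to almost invariant subsets of $X$, so $Z$ is ergodic by (R1).

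Apply \eqref{weak} to finite partitions of $Z$ on whose pieces $\zeta$ is nearly constant. We find that $\dist(\zeta\circ\pi_k\circ\gamma,\ \zeta\circ\gamma\circ\pi_k)\to0$ for each $\gamma$, and so $\df(\zeta\circ\pi_k)<\eps$ for large $k$. By Theorem~A or~B, there are equivariant maps $\phi_k:X\to X$ with $\dist(\zeta\circ\pi_k,\phi_k)\leq C\eps$. As $\eps$ is small, they are not constant, and so they preserve $m$.

The measures $(\pi_k,\phi_k)_*m$ are couplings of $\nu$ and $m$. A subsequence converges on measurable rectangles to a coupling $\omega$, which is $\Gamma$-invariant by \eqref{weak}. The function $d(\zeta(z),x)$ is a uniform limit of linear combinations of indicators of rectangles, so
\[
\int d(\zeta(z),x)\,d\omega(z,x)\leq C\eps.
\]
Disintegrate $\omega$ over $Z$ into probability measures $\omega_z$ on $X$. They satisfy $\omega_{\gamma z}=\gamma_*\omega_z$ almost everywhere. The measure $\tau=\int\omega_z\otimes\omega_z\,d\nu(z)$ on $X\times X$ is $\Gamma$-invariant, and $\int d(x,x')\,d\tau\leq2C\eps$. Integrating Lemma~\ref{separation} against $\tau$ and letting $j\to\infty$, we obtain
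\[
c_0\,\tau\{x\neq x'\}\leq\int d(x,x')\,d\tau\leq2C\eps.
\]
For small $\eps$, the diagonal therefore has $\tau$-measure greater than $1/2$.

It follows that $\omega_z$ has an atom of mass greater than $1/2$ for all $z$ in a set of positive measure. This set is invariant, so it has full measure. Let $f(z)$ be the location of the atom. Then $f:Z\to X$ is equivariant, and $f_*\nu\leq2m$. Since $m$ is ergodic, $f_*\nu=m$, and $f$ is the required factor map. \qed

\end{document}
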